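\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmold}{Theorem}
\newtheorem*{thmmain}{Theorem 4.3}
\newtheorem*{cormain}{Corollary 4.4}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tD}{\widetilde D}

\title[Orthogonal Shimura varieties]{An intrinsic characterization of orthogonal Shimura varieties}
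\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety of dimension at least $7$ which is not uniruled. Let $D\subset X$ be an ample divisor with smooth, pairwise transversal branches and ample double locus. We show that if the normalization of $D$ consists of orthogonal Shimura varieties, then $X$ is itself an orthogonal Shimura variety and $D$ is special. No ambient Shimura variety, no variation of Hodge structure on $X$ and no condition on the normal bundle of $D$ is assumed. In particular Hirzebruch-H\"ofer proportionality, a hypothesis in earlier criteria of Andr\'e-Oort type, becomes part of the conclusion.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the question whether a Shimura variety can be recognized, among all projective varieties, by finitely many Shimura varieties lying in it. We begin with the notions needed to state the answer.

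\subsection*{Notation}
All varieties are complex. Let $V$ be a real quadratic space of signature $(2,m)$, $m\ge3$. The \emph{Lie ball} $\D_m$ is a connected component of
$$
\{[z]\in\PP(V_\C)\mid (z,z)=0,\ (z,\bar z)>0\}.
$$
By an \emph{orthogonal Shimura variety} we mean a smooth connected projective variety with universal cover $\D_m$. Its fundamental group is an arithmetic lattice by Margulis' theorem \cite{mar}. We do not ask it to be a congruence subgroup. A \emph{special divisor} is a divisor which is the image of $\D_m\cap v^\perp$ for some $v\in V$ with $(v,v)<0$.

Let $X$ be a smooth connected projective variety of dimension $n$, and let $D\subset X$ be a reduced divisor with normalization $\nu:\tD\to X$. We call $D$ an \emph{arrangement} if $\tD$ is smooth, $\nu$ is an immersion, and distinct branches of $D$ through a point have distinct tangent spaces. Divisors with normal crossings are arrangements, and so are all finite unions of special divisors. The \emph{double locus}
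$$
D^{(2)}=\{(z_1,z_2)\in\tD\times\tD\mid z_1\ne z_2,\ \nu(z_1)=\nu(z_2)\}
$$
is smooth and projective of dimension $n-2$, and its two projections $p_1,p_2:D^{(2)}\to\tD$ are immersions.

We say that $D$ is \emph{doubly ample} if $D$ is the support of an ample effective divisor on $X$, and $p_1(D^{(2)})$ is the support of an ample effective divisor on $\tD$. For example, this holds if $D$ contains the supports of two ample effective divisors without common component.

\subsection*{Previous and new results}
The Andr\'e-Oort conjecture predicts that a subvariety of a Shimura variety with a Zariski dense set of special subvarieties is special. M\"uller-Stach, Viehweg and Zuo found that finitely many special subvarieties suffice, provided their normal bundles have the degree prescribed by \emph{Hirzebruch-H\"ofer proportionality}. For compact varieties, the orthogonal part of their result reads as follows.

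\begin{thmold}[{\cite[Thm.~4.4]{mvz}}]
Let $X$ be a smooth projective subvariety, of dimension $n\ge2$ and Picard number $\rho$, of a Shimura subvariety of $A_g$ of orthogonal type. Suppose that $X$ contains $\rho^2+\rho+1$ divisors $Z$ which are special subvarieties of orthogonal type and satisfy
\begin{equation*}\tag{HHP}
c_1(N_{Z/X})\cdot K_Z^{n-2}=-\tfrac1{n-1}K_Z^{n-1}.
\end{equation*}
Then $X$ is special of orthogonal type.
\end{thmold}

M\"uller-Stach and Zuo \cite{mz} replaced the divisors by a smoothable cycle of special curves satisfying a version of (HHP), and asked whether a single special curve could be enough. The Andr\'e-Oort conjecture has since been proved \cite{ts,pst}.

In all these results $X$ is given inside a Shimura variety, so that the uniformizing variation of Hodge structure (VHS) is present from the start. The same holds for the characterizations by Arakelov equalities, see \cite{cgt} and its references. The arithmeticity theorems of \cite{bfms,bu} start from a ball quotient. The theorem of Filip, Fisher and Lowe \cite{ffl} assumes no symmetry, but it starts from an analytic metric of negative curvature with infinitely many closed totally geodesic hypersurfaces.

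Our main result removes both the ambient Shimura variety and the condition (HHP). Apart from transversality and ampleness, the only information used about the divisors is the isomorphism type of their normalizations.

\begin{thmmain}
Let $X$ be a smooth projective variety of dimension $n\ge7$. Let $D\subset X$ be a doubly ample arrangement such that every component of $\tD$ is an orthogonal Shimura variety. Then one of the following holds.\\
{\rm (a)} $X$ is an orthogonal Shimura variety, and $D$ is a union of special divisors.\\
{\rm (b)} A finite \'etale cover of $X$ is a smooth $\PP^1$-fibration over an orthogonal Shimura variety.
\end{thmmain}

For instance, a variety of Picard number one and dimension $n\geq 7$ is a Shimura variety as soon as it contains an arrangement of two divisors whose normalizations are orthogonal Shimura varieties. The hypothesis of the theorem is necessary whenever a special divisor exists at all, and it can then be met by a single irreducible divisor. Special divisors always exist in odd dimension, so we obtain:

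\begin{cormain}
Let $X$ be a smooth projective variety of odd dimension $n\ge7$ which is not uniruled. Then $X$ is an orthogonal Shimura variety if and only if it contains an irreducible doubly ample arrangement whose normalization is an orthogonal Shimura variety.
\end{cormain}

Theorem 4.3 can also be read as a counterpart, in negative curvature, of the classical recognition of projective spaces and quadrics by a hyperplane section. Singular divisors cannot be avoided here, since an aspherical variety of dimension at least two is never a smooth ample divisor \cite{som}.

The proof has three steps. In Section 2 the Chern classes of $X$ force the branches of $D$ to have proportional invariants along the double locus. This implies that the normal sequence of $\tD$ splits. In Section 3 we extend the conformal structure of $\tD$ in the normal direction, reading off the missing coefficient from the Atiyah class of $X$. In Section 4 we glue the resulting flat bundles and show that they come from a VHS on $X$. Section 5 contains a weaker analogue for ball quotients.

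The relation between conformal structures and Atiyah classes is due to Kobayashi and Ochiai \cite{ko}. The idea of thickening a Higgs bundle in the normal direction, and of transporting Hodge theoretic data along a connected union of special subvarieties, is taken from \cite{mz}. There the thickening is the restriction of a given VHS, whereas here it has to be constructed. We only treat compact varieties. We do not know whether the bound $n\ge7$ is optimal, nor whether case (b) occurs.

\section{Basic setup}

Let $Z$ be an orthogonal Shimura variety of dimension $m$. On a finite \'etale cover of $Z$ the standard representation defines a real VHS $\V_Z$, with Higgs bundle
$$
L\oplus E\oplus L^{-1},\qquad E=T_Z\otimes L .
$$
The ample line bundle $\Lambda=L^2$ and the VHS $\End(\V_Z)$ are defined on $Z$ itself. So is the \emph{conformal structure}
$$
q:S^2T_Z\longrightarrow\Lambda^{-1},
$$
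which identifies $T_Z$ with $\Omega^1_Z\otimes\Lambda^{-1}$. Put $\ell=\frac12c_1(\Lambda)$, so that $c_1(K_Z)=m\ell$. Since $L\oplus E\oplus L^{-1}$ has trivial real Chern classes,
\begin{equation}\label{ch}
\operatorname{ch}(T_Z)=(m+2)e^{-\ell}-1-e^{-2\ell}.
\end{equation}
Let $\langle\ ,\ \rangle$ be the K\"ahler metric given by the curvature of $L$. Its curvature tensor is the negative of that of the quadric:
\begin{equation}\label{curv}
R(\xi,\bar\eta)\zeta=-\langle\xi,\eta\rangle\zeta-\langle\zeta,\eta\rangle\xi+q(\xi,\zeta)\,\eta^\dagger,
\qquad q(\eta^\dagger,\cdot)=\langle\cdot,\eta\rangle .
\end{equation}

We use two theorems of Margulis \cite[Ch.~VII, IX]{mar}. First, $H^1(Z,\U)=0$ for every complex local system $\U$. Second, a Zariski dense representation of $\pi_1(Z)$ in a non-compact, absolutely simple, adjoint real group extends to $SO(2,m)^+$, after restriction to a subgroup of finite index (superrigidity).

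By \emph{Nakano vanishing} we mean that $H^j(Y,\Omega^i_Y\otimes P^{-1})=0$ for $Y$ smooth projective, $P$ ample and $i+j<\dim Y$. We will often use that a section of a numerically trivial line bundle on a connected projective manifold is either zero or nowhere zero.

\begin{lemma}\label{inj}
Let $Y$ be smooth projective and let $A=\sum a_jA_j$ be an ample effective divisor. Let $Y_j\to A_j$ be finite surjections from smooth varieties. For a semisimple local system $\U$ on $Y$ and $k<\dim Y$, the map $H^k(Y,\U)\to\bigoplus_jH^k(Y_j,\U)$ is injective.
\end{lemma}

\begin{proof}
Cup product with $[A]$ factors through this map. It is injective by the hard Lefschetz theorem for semisimple local systems \cite[Lemma 2.6]{sim}.
\end{proof}

The next lemma describes hypersurfaces of $Z$. Its first part is a pointwise form of the relative proportionality inequality of \cite{mvz}.

\begin{lemma}\label{hyp}
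Let $p:W\to Z$ be an immersion of a connected projective manifold of dimension $m-1\ge3$, with normal bundle $N_p$. Put $t=c_1(N_p)+p^*\ell$.\\
{\rm (a)} The class $t$ is nef.\\
{\rm (b)} If $t=0$, then $q$ is non-degenerate on $T_W$.\\
{\rm (c)} If $C\to W$ is a smooth projective curve with $t\cdot C=0$, then $T_W|_C$ is a direct summand of $T_Z|_C$.\\
{\rm (d)} Let $F$ be a numerically trivial line bundle on $W$. Then every homomorphism $T_W\to p^*T_Z\otimes F$ has the form $dp\otimes c$ with $c\in H^0(W,F)$.
\end{lemma}

\begin{proof}
Let $\xi$ be tangent to $W$, let $\zeta$ be a unit normal vector, and let $I\!I$ be the second fundamental form. By \eqref{curv} and the curvature formula for quotient bundles, $t$ is represented by the $(1,1)$-form
$$
\xi\longmapsto |I\!I(\xi,\cdot)|^2+|q(\xi,\zeta)|^2 .
$$
This gives (a). If $t=0$, the form vanishes. Then the Hermitian normal line is $q$-orthogonal to $T_W$, which gives (b). If $t\cdot C=0$, then $I\!I(\xi,\cdot)=0$ for $\xi$ tangent to $C$. So the Hermitian complement of $T_W|_C$ is holomorphic, which gives (c).

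For (d) we may pass to a finite \'etale cover and assume that $\V_Z$ exists. The complex
$$
L\stackrel{\theta}{\longrightarrow}E\otimes\Omega^1_W\stackrel{\theta}{\longrightarrow}L^{-1}\otimes\Omega^2_W,
$$
placed in degrees $0,1,2$, is a direct summand of the Higgs complex of $p^*\V_Z$. By Kodaira-Saito vanishing \cite{ara}, the Higgs complex of a polarized VHS, twisted by the inverse of an ample line bundle, has no hypercohomology in degrees less than $\dim W$. Twisting by $L^{-1}\otimes F$, we find that ${\mathbb H}^1$ vanishes for
$$
F\stackrel{dp}{\longrightarrow}p^*T_Z\otimes\Omega^1_W\otimes F\longrightarrow\Omega^2_W\otimes\Lambda^{-1}\otimes F .
$$
The last term has no sections by Nakano vanishing. Hence every section of the middle term is a cocycle, and so it comes from $H^0(W,F)$.
\end{proof}

\section{Proportionality along the double locus}

In Sections 2 to 4, $X$ and $D$ are as in Theorem 4.3. We write $N=\nu^*T_X/T_{\tD}$ for the normal bundle. The symbols $\Lambda$, $\ell$ and $q$ refer to the structures of Section 1 on the components of $\tD$.

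On a connected component $W$ of $D^{(2)}$, an index $i\in\{1,2\}$ denotes pullback by $p_i$. Thus $T=T_X|_W$ contains two subbundles $T_i=p_i^*T_{\tD}$ with
$$
T_1\cap T_2=T_W,\qquad T_1+T_2=T .
$$
The normal bundle of $p_1$ is $T_1/T_W\cong N_2$, and that of $p_2$ is $N_1$.

\begin{proposition}\label{match}
One has $\ell_1=\ell_2$ and $c_1(N_1)=c_1(N_2)$ in $H^2(W,\R)$.
\end{proposition}

\begin{proof}
Put $\mu_i=-c_1(N_i)$ and $a_k=n+1-2^k$. Computing $\operatorname{ch}(T)$ along either branch by \eqref{ch}, we get
\begin{equation}\label{power}
a_k\ell_1^k+\mu_1^k=a_k\ell_2^k+\mu_2^k\qquad(k\ge1).
\end{equation}
Write $\ell_1=h+u$ and $\ell_2=h-u$, so that $h$ is ample. For $k=1$, equation \eqref{power} says that $\mu_1=v-a_1u$ and $\mu_2=v+a_1u$ for some class $v$. For $k=2$ it gives $a_1uv=a_2uh$. For $k=3$ and $k=4$ it gives
\begin{align*}
u\,\big(a_3(3h^2+u^2)-a_1(3v^2+a_1^2u^2)\big)&=0,\\
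u\,\big(a_4h(h^2+u^2)-a_1v(v^2+a_1^2u^2)\big)&=0 .
\end{align*}
We eliminate $v$ by means of $a_1uv=a_2uh$. Up to non-zero factors, the two equations become
\begin{align*}
u\,\big(6h^2+(n-1)(n^2-4n+6)u^2\big)&=0,\\
uh\,\big(4(2n-3)h^2+(n-1)^2(n^2-6n+12)u^2\big)&=0 .
\end{align*}
Multiply the first by $h$. This yields a linear system for $uh^3$ and $u^3h$ with determinant $-2n(n-1)(n-3)(n+2)\ne0$. Hence $uh^3=0$. Since $\dim W=n-2\ge5$, the hard Lefschetz theorem implies $u=0$.
\end{proof}

From now on we put
$$
t=c_1(N)+\ell\in H^2(\tD,\R).
$$
By Proposition \ref{match}, the two pullbacks of $t$ to $W$ agree, and they equal the class of Lemma \ref{hyp} for either $p_1$ or $p_2$. In particular $t|_W$ is nef.

\begin{proposition}\label{split}
The sequence $0\to T_{\tD}\to\nu^*T_X\to N\to0$ splits.
\end{proposition}

\begin{proof}
Let $Z$ be a component of $\tD$ and $P=N\otimes\Lambda$. By means of $q$, the extension class lies in $H^1(Z,\Omega^1_Z\otimes P^{-1})$. We show that this group is zero.

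Let $B$ be an ample divisor on $Z$ supported on $p_1(D^{(2)})$. The class $c_1(P)=t+\ell$ is ample on every $W$, so $P$ is ample on $B$. Ampleness is open in families. Hence $P$ is ample on a general, smooth member $Y$ of $|kB|$, for $k$ large.

Put $P_j=P(jY)$ for $j\ge0$. The bundle $(\Omega^1_Z\otimes P_j^{-1})|_Y$ is an extension of $\Omega^1_Y\otimes P_j^{-1}$ by $P_{j+1}^{-1}|_Y$. So its $H^1$ is zero by Nakano vanishing. It follows that all the maps
$$
H^1(Z,\Omega^1_Z\otimes P_{j+1}^{-1})\longrightarrow H^1(Z,\Omega^1_Z\otimes P_j^{-1})
$$
are surjective. The left hand side vanishes for large $j$, by Serre duality and Serre vanishing.
\end{proof}

We fix a splitting $\nu^*T_X=T_{\tD}\oplus N$. On $W$ we then regard $N_1$ and $N_2$ as line subbundles of $T$, with $T=T_i\oplus N_i$.

\section{Thickening of the conformal structure}

We look for an extension of $q$ to $\nu^*T_X$ of the form $q\oplus c$, where $c$ is a section of
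$$
\sM=N^{-2}\otimes\Lambda^{-1},\qquad c_1(\sM)=-2t .
$$
It should induce the same conformal structure on $T_{X,x}$ for all branches through a point $x$.

Consider the Atiyah class $a\in H^1(X,\Omega^1_X\otimes\Omega^1_X\otimes T_X)$ of $T_X$. It is represented by the curvature of a K\"ahler metric, so it is symmetric in the first two factors. Pull it back to $\tD$ and restrict the first argument to $T_{\tD}$. The result is the Atiyah class of $T_{\tD}\oplus N$. This has two consequences:
\begin{itemize}
\item[(A1)] The component $T_{\tD}\otimes N\to T_{\tD}$ of $\nu^*a$ is zero.
\item[(A2)] The restriction of $\nu^*a$ to $T_{\tD}\otimes T_{\tD}$ is represented by \eqref{curv}.
\end{itemize}
The component $N\otimes N\to T_{\tD}\cong\Omega^1_{\tD}\otimes\Lambda^{-1}$ is a class
$$
\gamma\in H^1(\tD,\Omega^1_{\tD}\otimes\sM).
$$
It depends on the second order neighbourhood of $\tD$ in $X$. For a smooth projective curve $C\to\tD$ we denote its pullback to $H^1(C,\Omega^1_C\otimes\sM)$ by $\gamma_C$. We write $\omega\in H^1(\tD,\Omega^1_{\tD})$ for the class of $\langle\ ,\ \rangle$, and $\omega_C$ for its pullback.

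\begin{lemma}\label{local}
For each component $W$ of $D^{(2)}$ there are an isomorphism $\Lambda_1\cong\Lambda_2$ and sections $c_{W,i}\in H^0(W,\sM_i)$ with the following properties.\\
{\rm (a)} The forms $q_1\oplus c_{W,1}$ and $q_2\oplus c_{W,2}$ on $T$ coincide.\\
{\rm (b)} If $C\to W$ is a smooth projective curve with $t\cdot C=0$, mapped to $\tD$ by $p_i$, then $\gamma_C=c_{W,i}\,\omega_C$.
\end{lemma}

\begin{proof}
\emph{First case: $t|_W\ne0$.} As $t|_W$ is nef, a line bundle of class $-2t$ has no sections on $W$. The form $q_2$ turns the conormal sequence of $p_2$ into
$$
0\longrightarrow N_1^{-1}\otimes\Lambda_2^{-1}\longrightarrow T_2\longrightarrow\Omega^1_W\otimes\Lambda_2^{-1}\longrightarrow0 .
$$
Twist by $N_1^{-1}$. The left term then has class $-2t$. The right term has no sections by Nakano vanishing, because $t+\ell$ is ample. So $\Hom(N_1,T_2)=0$, which means that $N_1=N_2$ as subbundles of $T$.

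Both $T_1$ and $T_2$ therefore map isomorphically onto $T'=T/N_1$, and we view $q_1$ and $q_2$ as forms on $T'$. Apply Lemma \ref{hyp}(d) to
$$
q_1^{-1}q_2:T_W\longrightarrow T'\otimes\Lambda_1\otimes\Lambda_2^{-1}.
$$
This gives an isomorphism $\Lambda_1\cong\Lambda_2$ for which $q_2-q_1$ vanishes on $T_W\otimes T'$. Then $q_2-q_1$ is a section of $(T'/T_W)^{-2}\otimes\Lambda_1^{-1}$, which has class $-2t$. Hence $q_1=q_2$, and (a) holds with $c_{W,1}=c_{W,2}=0$.

For (b) take $i=1$. Let $b$ be the class induced by $a$ with values in ${\mathcal H}om(T\otimes N_1,T')$. Applying (A1) along both branches, we see that its restrictions to $T_1\otimes N_1$ and to $T_2\otimes N_1$ are zero. On $C$ we have $T_2=T_W\oplus e$ for a line bundle $e$, by Lemma \ref{hyp}(c). So $T|_C=T_1\oplus e$ with $e\subset T_2$. Thus $b$ vanishes on $C$, and so does $\gamma_C$.

\emph{Second case: $t|_W=0$.} By Lemma \ref{hyp}(b) there are $q_i$-orthogonal decompositions $T_i=T_W\oplus e_i$. By Lemma \ref{hyp}(d) there is an isomorphism $\Lambda_1\cong\Lambda_2$ for which $q_1=q_2$ on $T_W$. We have
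$$
T=T_W\oplus U,\qquad U=e_1\oplus e_2,\qquad T_W\cong\Omega^1_W\otimes\Lambda_1^{-1}.
$$
The line bundles $e_i$ and $N_i$ all have class $-\ell$. Nakano vanishing gives $\Hom(N_i,T_W)=0$. Hence $N_i\subset U$, and $U=e_i\oplus N_i$.

Let $Q$ be the unique symmetric form on $U$, with values in $\Lambda_1^{-1}$, which equals $q_1$ on $e_1$, equals $q_2$ on $e_2$, and satisfies $Q(e_1,N_1)=0$. Let
$$
a_U\in H^1(W,\Omega^1_W\otimes S^2U^\vee\otimes\Lambda_1^{-1})
$$
be the component $S^2U\to T_W$ of $a$. We claim that
\begin{equation}\label{aU}
a_U=Q\cdot\omega .
\end{equation}
Here $\omega$ denotes the pullback under $p_1$ or $p_2$; these agree by Proposition \ref{match}.

Take $\xi,\zeta\in e_i$ and $\eta\in T_W$ in \eqref{curv}. The first two terms lie in $U$. The third maps to $q_i(\xi,\zeta)\langle\cdot,\eta\rangle$ in $\Omega^1_W\otimes\Lambda_1^{-1}$. By (A2), the claim therefore holds on $e_1\otimes e_1$ and on $e_2\otimes e_2$. On $e_1\otimes N_1$ both sides vanish, by (A1). So it holds on $e_1\otimes U$, in particular on $e_1\otimes e_2$. This proves \eqref{aU}.

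Now use (A1) along the second branch. Together with \eqref{aU} it gives $Q(e_2,N_2)\cdot\omega=0$. The factor $Q(e_2,N_2)$ is a section of a numerically trivial line bundle, and $\omega\ne0$. Hence $Q(e_2,N_2)=0$.

Put $c_{W,i}=Q|_{N_i}$. Both forms in (a) are then equal to $q_1|_{T_W}\oplus Q$. Restricting \eqref{aU} to $N_i\otimes N_i$ gives (b).
\end{proof}

Since $\gamma$ lives on $\tD$, part (b) ties together the sections obtained on different components $W$.

\begin{proposition}\label{thick}
There is a section $c\in H^0(\tD,\sM)$ with $p_i^*c=c_{W,i}$ for all $W$ and $i$. It is either identically zero or nowhere zero on $\tD$.
\end{proposition}

\begin{proof}
The construction in Lemma \ref{local} is symmetric in the two branches. So we only need to consider $p_1$, and we write $c_W=c_{W,1}$. Let $Z$ be a component of $\tD$ and $B=Z\cap p_1(D^{(2)})$.

Suppose that $w\in W$ and $w'\in W'$ have the same image in $B$. We show that $c_W(w)=c_{W'}(w')$. We may assume that $c_W(w)\ne0$, so that $c_W$ trivializes $\sM$ on $W$. Every component of $W\times_ZW'$ has dimension at least $n-3$. Choose an irreducible curve in it through $(w,w')$, and let $C$ be its normalization. Then $\sM$ is trivial on $C$, so $t\cdot C=0$. Lemma \ref{local}(b) gives
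$$
c_W\,\omega_C=\gamma_C=c_{W'}\,\omega_C .
$$
As $C\to Z$ is finite, $\omega_C\ne0$. Hence $c_W=c_{W'}$ on $C$.

The $c_W$ thus define a continuous section $c_B$ of $\sM$ over $B$, whose zero set is open and closed. Since $B$ supports an ample divisor, it is connected and $\pi_1(B)\to\pi_1(Z)$ is surjective.

If $c_B=0$, put $c=0$ on $Z$. Otherwise $c_B$ has no zeros, and $c_1(\sM)=0$ on $Z$ by Lemma \ref{inj}. Then $\sM|_Z$ is unitary flat, and the holomorphic sections $c_W$ are flat. So the monodromy of $\sM$ is trivial on $B$, hence on $Z$, and $c_B$ extends to a flat section $c$ over $Z$.

Finally, Lemma \ref{local}(a) shows that $c_{W,1}$ vanishes if and only if $c_{W,2}$ does. Since $D$ is connected, the same alternative holds on all components $Z$.
\end{proof}

\section{Parallel transport along the arrangement}

Put $\hat q=q\oplus c$. If $c$ is nowhere zero, let $r=n$ and $T'=\nu^*T_X$. If $c=0$, let $r=n-1$ and $T'=\nu^*T_X/N$. In both cases $\hat q$ is a non-degenerate form on the bundle $T'$ of rank $r$. By Lemma \ref{local}(a), the triple $(T',\Lambda,\hat q)$ is the pullback of a continuous triple on $D$. Indeed, $T'$ and $\Lambda^{-1}$ are quotients of $\nu^*T_X$ and $\nu^*S^2T_X$ whose kernels do not depend on the branch.

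The hypotheses of Theorem 4.3 pass to finite \'etale covers of $X$, and its conclusions descend from them. We shall replace $X$ by such covers freely.

\begin{proposition}\label{glue}
After a finite \'etale cover there is a local system $\V$ on $X$, with Zariski dense monodromy in $SO(r+2,\C)$, whose restriction to each component $Z$ of $\tD$ is
$$
\V_Z\quad\text{if }r=n-1,\qquad\qquad\V_Z\oplus\chi_Z\quad\text{if }r=n .
$$
Here $\V_Z$ is a linear lift of the uniformizing representation, the sum is orthogonal, and $\chi_Z$ has rank one. For $r=n$, distinct branches through $x\in D$ give distinct lines $\chi$ in $\V_x$.
\end{proposition}

\begin{proof}
On $\tD$ consider $\sV=\sO\oplus T'\oplus\Lambda^{-1}$, with the $\Lambda^{-1}$-valued quadratic form $(x,\zeta,y)\mapsto\hat q(\zeta,\zeta)-2xy$ and the Higgs field
$$
\theta(\xi)(x,\zeta,y)=\big(0,\ x\xi,\ \hat q(\xi,\zeta)\big),\qquad\xi\in T_{\tD}.
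$$
Locally $\sV\otimes L$ is the Higgs bundle $L\oplus E\oplus L^{-1}$ of $\V_Z$. For $r=n$ there is the additional summand $\chi=N\otimes L$, with zero Higgs field, whose square is trivialized by $c$.

Hence $\End(\sV)$ is the Higgs bundle of a polarized VHS on $\tD$. Through the Hodge decomposition, the underlying smooth bundle carries a flat connection. This connection respects the algebra structure and the adjoint involution. As a continuous bundle of algebras with involution, $\End(\sV)$ is defined on $D$.

On $W$, the identification of $p_1^*\End(\sV)$ with $p_2^*\End(\sV)$ is holomorphic. It commutes with the Higgs fields, since these are given by the same formula for $\xi\in T_W$. On a compact K\"ahler manifold, a homomorphism between the Higgs bundles of two polarized VHS is flat \cite[Lemma 1.2]{sim}. So the connections on any two branches agree on their intersection.

Choose a neighbourhood of $x\in D$ in which the branches and their pairwise intersections are contractible. Any element of the fibre at $x$ extends to a flat section on each branch, and these sections agree on the intersections. We obtain a local system of algebras with involution on $D$, that is, a representation $\pi_1(D)\to PO(r+2,\C)$.

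As $D$ supports an ample divisor, $\pi_1(D)=\pi_1(X)$ by the Lefschetz theorem. By Selberg's lemma the representation lifts to $SO(r+2,\C)$, with torsion free image, on a subgroup of finite index. This defines $\V$.

By Borel density, the Zariski closure of the monodromy contains $SO(\V_Z)$. This finishes the proof for $r=n-1$. For $r=n$, the line $N_i$ is the $\hat q$-orthogonal complement of $T_i$, so $N_1\ne N_2$ at each point of the non-empty double locus. The Lie algebra of the Zariski closure thus contains two distinct copies of the maximal subalgebra $\mathfrak{so}_{n+1}$ of $\mathfrak{so}_{n+2}$.
\end{proof}

\begin{proposition}\label{vhs}
The local system $\V$ is rigid as a representation in $SO(r+2,\C)$. It underlies a polarized real VHS with Hodge numbers $(1,r,1)$. The period map $\varphi:\widetilde X\to\D_r$ sends the universal cover of each $Z$ isomorphically onto $\D_r$ if $r=n-1$, and onto $\D_r\cap\chi_Z^\perp$ if $r=n$.
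\end{proposition}

\begin{proof}
By Lemma \ref{inj}, $H^1(X,\mathfrak{so}(\V))$ injects into $H^1(\tD,\mathfrak{so}(\V))$, which is zero by Margulis' theorem. So $\V$ is rigid. A reductive representation which is rigid inside the Zariski closure of its image underlies a polarized complex VHS \cite[Lemma 4.5]{sim}.

On an irreducible local system, such a VHS is unique up to a shift of the grading. Moreover, the isotypic decomposition of any polarized VHS is a decomposition into sub-VHS \cite[Prop.~1.13]{del}. Since $\V$ is self-dual, we can index its Hodge bundles by half-integers in such a way that $\V\cong\V^\vee$ preserves degrees. The summands $\V_Z$ and $\chi_Z$ are then self-dual sub-VHS. So their degrees are $1,0,-1$ and $0$ respectively, and the Hodge numbers of $\V$ are $(1,r,1)$.

The polarization and the quadratic form differ by a flat antilinear automorphism of $\V$, whose square is a real scalar. This scalar is positive, because $\V_Z$ is real. Hence $\V$ is real of signature $(2,r)$. The last assertion holds because $\V_Z$ is the tautological VHS.
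\end{proof}

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety of dimension $n\ge7$. Let $D\subset X$ be a doubly ample arrangement such that every component of $\tD$ is an orthogonal Shimura variety. Then one of the following holds.\\
{\rm (a)} $X$ is an orthogonal Shimura variety, and $D$ is a union of special divisors.\\
{\rm (b)} A finite \'etale cover of $X$ is a smooth $\PP^1$-fibration over an orthogonal Shimura variety.
\end{theorem}

\begin{proof}
Let $\ell_X$ be the class of the top Hodge bundle of $\V$, so that $\nu^*\ell_X=\ell$.

\emph{The case $r=n$.} At a point of the double locus, $d\varphi$ maps $T_1$ and $T_2$ onto distinct hyperplanes, by Propositions \ref{glue} and \ref{vhs}. So $\det d\varphi$ is not identically zero. Its zero divisor on $X$ has class $c_1(K_X)-n\ell_X$.

Since $\sM$ is trivial, $c_1(N)=-\ell$. Therefore
$$
\nu^*c_1(K_X)=(n-1)\ell-c_1(N)=n\ell .
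$$
By Lemma \ref{inj}, the zero divisor has class zero, so it is empty. Thus $\varphi$ is a local isomorphism. The metric pulled back by $\varphi$ descends to the compact manifold $X$ and is therefore complete. So $\varphi$ is a covering, and $\widetilde X\cong\D_n$. The components of $D$ are special by Proposition \ref{vhs}. This is (a).

\emph{The case $r=n-1$.} Let $\Gamma$ be the monodromy group of $\V$. It is torsion free. We first show that it is a lattice in $SO(2,n-1)$.

By rigidity, $\V$ is defined over a number field $k$. We use the Katzarkov-Zuo reduction in the following form (\cite[Prop.~1.4.7]{eys}, \cite{cdy}). Given a reductive representation of $\pi_1(X)$ over a non-archimedean local field, there is a morphism $s$ from $X$ onto a projective variety, which contracts an irreducible subvariety precisely when the representation is bounded on its normalization.

Apply this at a finite place of $k$. The representation is bounded on each $Z$, because $\pi_1(Z)$ is arithmetic. So $s$ contracts the support of an ample divisor to a point, and is therefore constant. Hence $\Gamma$ is bounded at every finite place, and it preserves an $\sO_k$-lattice.

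Every Galois conjugate $\V^\sigma$ is again rigid, so it underlies a polarized complex VHS. The group $\Gamma$ acts freely and properly discontinuously on the product $\mathcal D$ of the corresponding period domains. Let $\Phi:X\to\Gamma\backslash\mathcal D$ be the period map. Let $\alpha=i\operatorname{tr}(\theta\wedge\theta^*)$ be the closed semipositive $(1,1)$-form attached to the Higgs field of $\bigoplus_\sigma\V^\sigma$. Its kernel is $\ker d\Phi$.

By superrigidity, the projective monodromy of each $\V^\sigma|_Z$ is either bounded or virtually extends to $SO(2,n-1)^+$. So $\alpha|_Z$ is an invariant form, and its class is a multiple of $\ell$. The factor does not depend on $Z$, by Proposition \ref{match} and the connectedness of $D$. Lemma \ref{inj} then shows that $[\alpha]$ is a multiple of $\ell_X$.

But $\ell_X^n=0$, as $\varphi$ has rank at most $n-1$. Hence $\alpha^n=0$, and $\Phi(X)$ has dimension at most $n-1$. Since $\Phi$ is immersive on $Z$, it follows that $Z$ maps onto the normalization $Y$ of $\Phi(X)$. Consequently the image of $\pi_1(Z)$ has finite index in $\pi_1(Y)$, and so in $\Gamma$. Thus $\Gamma$ is a cocompact lattice.

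Now $\varphi$ induces a morphism $f:X\to M=\Gamma\backslash\D_{n-1}$, and $\tD\to M$ is \'etale. The critical locus of $f$ is disjoint from $D$, hence finite. It is the degeneracy locus of a map from a bundle of rank $n$ to one of rank $n-1$, so all its components have codimension at most two. It is therefore empty. After a Stein factorization, which is \'etale, $f$ is a smooth family of connected curves of some genus $g$.

Suppose $g\ge1$. A homomorphism from an irreducible lattice of higher rank to a mapping class group has finite image \cite{fm}. For $g=1$ this also follows from property (T). After a finite \'etale base change, $R^1f_*\Q$ is thus constant, and so $H^1(X,\Q)\ne0$. This contradicts Lemma \ref{inj}, because $H^1(\tD,\Q)=0$. Hence $g=0$, which is (b).
\end{proof}

\begin{corollary}
Let $X$ be a smooth projective variety of odd dimension $n\ge7$ which is not uniruled. Then $X$ is an orthogonal Shimura variety if and only if it contains an irreducible doubly ample arrangement whose normalization is an orthogonal Shimura variety. For even $n\geq 8$, the same condition characterizes the orthogonal Shimura varieties which contain a special divisor.
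\end{corollary}

\begin{proof}
Sufficiency is Theorem \ref{main}. Conversely, let $X$ be an orthogonal Shimura variety. For odd $n$ its lattice comes from a quadratic form over a totally real field, so $X$ contains a special divisor. Translating one special divisor by the commensurator gives infinitely many.

They correspond to closed orbits of the maximal connected subgroup $SO(2,n-1)^+$ of $SO(2,n)^+$, and these equidistribute \cite{ms}. So the normalized classes of the divisors converge to a positive multiple of $c_1(K_X)$; see also \cite{km}. In particular one of them, say $D$, is ample. Its branches are totally geodesic, so it is an arrangement. On $\tD$ the double locus supports an effective divisor of class $\nu^*[D]-c_1(N)=\nu^*[D]+\ell$, which is ample.
\end{proof}

In the setting of \cite{mvz,mz} we obtain a criterion which needs neither (HHP) nor an orthogonal Shimura variety containing $X$.

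\begin{corollary}
Let $A_g$ be a fine moduli space of principally polarized abelian varieties with level structure, and let $X\subset A_g$ be a smooth projective subvariety of dimension at least $7$. Suppose that $X$ contains a doubly ample arrangement of special subvarieties of orthogonal type. Then $X$ is special of orthogonal type.
\end{corollary}

\begin{proof}
There are no rational curves in $A_g$, so $X$ is an orthogonal Shimura variety. By Mok's rigidity theorem in higher rank \cite{mok}, it is totally geodesic in $A_g$. It contains a special point, so it is special \cite[Thm.~4.3]{moo}.
\end{proof}

\begin{remark}
Some bound on $n$ is needed: every projective surface contains a doubly ample arrangement of curves uniformized by the disc. The assumption that $\nu$ is an immersion is needed as well. Indeed, a general projection makes any $(n-1)$-dimensional orthogonal Shimura variety the normalization of a hypersurface in $\PP^n$.
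\end{remark}

\section{Divisors of unitary type}

The proof of Proposition \ref{split} uses the conformal structure, and it does not apply to ball quotients. For these, Yau's inequality gives a substitute when the divisors are pluricanonical. Again nothing is assumed about the normal bundles.

\begin{theorem}
Let $X$ be a smooth projective variety of dimension $n\ge5$ with $K_X$ ample. Let $A$ and $B$ be effective divisors without common component, both numerically equivalent to positive multiples of $K_X$. Assume that the support $D$ of $A+B$ is an arrangement, and that all components of $\tD$ are ball quotients. Then $X$ is a ball quotient and $D$ is totally geodesic.
\end{theorem}

\begin{proof}
Put $\ell=c_1(K_{\tD})/n$ and $t=c_1(N)+\ell$. Then $\operatorname{ch}(\sO\oplus T_{\tD})=ne^{-\ell}$, and so $\operatorname{ch}(\sO\oplus\nu^*T_X)=e^{-\ell}(n+e^t)$. The discriminant of a bundle is invariant under twists, so
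\begin{equation}\label{disc}
\nu^*\beta=-n\,t^2,\qquad\text{where }\beta=2(n+1)c_2(X)-nc_1(X)^2 .
\end{equation}

On a component $W$ of $D^{(2)}$ put $\tau_1=c_1(N_2)+\ell_1$ and $\tau_2=c_1(N_1)+\ell_2$. As in Lemma \ref{hyp}, $\tau_i$ is represented by the form $|I\!I(\xi,\cdot)|^2$ of the immersion $p_i$. By Hwang's theorem \cite{hw}, a subvariety of a compact ball quotient with degenerate Gauss map is totally geodesic. So each $\tau_i$ is either zero, or nef and big. Now
$$
e^{-\ell_1}(n-e^{\tau_1})=\operatorname{ch}(\sO\oplus T_W)=e^{-\ell_2}(n-e^{\tau_2}).
$$
Taking logarithms and comparing the terms of degrees one, two and three gives
$$
(n-1)\ell_1+\tau_1=(n-1)\ell_2+\tau_2,\qquad\tau_1^2=\tau_2^2,\qquad\tau_1^3=\tau_2^3 .
$$
Since $\dim W\ge3$, all the numbers $\tau_1^j\tau_2^{n-2-j}$ are equal. If they vanish, then $\tau_1=\tau_2=0$. Otherwise $\tau_1=\tau_2$ by the equality case of the Khovanskii-Teissier inequalities for nef and big classes \cite[Thm.~D]{bfj}. In both cases $\ell_1=\ell_2$, and $t|_W=\tau_1$ is nef.

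The cycle $A\cdot B$ is a positive combination of images of components $W$. So \eqref{disc} gives $\beta\cdot K_X^{n-2}\le0$. By Yau's theorem \cite{yau}, the opposite inequality always holds, with equality only for ball quotients. Hence $X$ is a ball quotient.

Equality also shows that $t$ is not big, and hence is zero, on each $W$ lying over $A\cap B$. By Lemma \ref{inj}, $t=0$ on $\tD$. Thus $c_1(N)+\frac1{n+1}\nu^*c_1(K_X)=0$. This class is represented by the form $|I\!I(\xi,\cdot)|^2$ of the immersion $\nu$, which is therefore totally geodesic.
\end{proof}

\end{document}
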